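# Finite Local Rings as Unramified Galois Deformation Rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p\ge5$, we prove that every finite local ring with residue field $\mathbb F_p$ is the universal everywhere unramified deformation ring of an absolutely irreducible two-dimensional Galois representation. The representation can be taken to be the $p$-torsion of $X_0(11)$ or $X_0(17)$ over a totally real field. For $p\ge7$, we realize every ring that Boston's conjecture allows for a non-dihedral representation over $\mathbb F_p$. The main tool is a version of Ozaki's theorem that applies to non-split extensions and needs control of only part of the class group.

## 1. Introduction

Let $p$ be an odd prime, $\Gamma$ a finite group, $P$ a normal $p$-subgroup, and $\Delta=\Gamma/P$. The extension need not split, and $p$ may divide $|\Delta|$. Modules for these groups will be finite-dimensional over $\mathbb F_p$. For a Galois extension of number fields $L/F$ and a $\mathrm{Gal}(L/F)$-module $M$, put
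$$h(L/F,M)=\dim\mathrm{Hom}_{\mathrm{Gal}(L/F)}(\mathrm{Cl}_L,M),\qquad a(L/F,M)=\sum_{v\mid\infty}\dim M^{G_v},$$
where $G_v$ is a decomposition group at the place $v$ of $F$.

Ozaki [Oz] showed that every finite $p$-group is the Galois group of a $p$-class field tower. Hajir, Maire and Ramakrishna [HMR] and Kim [Ki] bounded the degree of the base field, and Maire and Sankara [MS] added splitting conditions. Iorga [Io] treated the groups $P\rtimes\Delta$ with $p\nmid|\Delta|$. She starts from a suitable $\Delta$-extension whose class number is prime to $p$ and whose base contains $\mu_p$. Our first theorem restricts only the simple modules that occur in $P$, together with the trivial one.

**Theorem 1.** *There is a constant $C=C(\Gamma)$ with the following property. Let $\mathcal M$ be a set of simple $\Delta$-modules containing $\mathbb F_p$ and every chief factor of $\Gamma$ inside $P$. Let $K/E$ be a Galois extension of number fields with group $\Delta$ such that*

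- *$\zeta_p\notin K$, and all ramification indices of $K/E$ are prime to $p$,*
- *$h(K/E,M)=0$ and $a(K/E,M)\ge C$ for all $M\in\mathcal M$.*

*Then there are a tower $F/E$ of cyclic extensions of degree $p$, linearly disjoint from $K$, and an extension $H/KF$ such that*

1. *$H/F$ is Galois with group $\Gamma$, compatibly with $\mathrm{Gal}(KF/F)=\Delta$,*
2. *$H/KF$ is unramified everywhere,*
3. *$h(H/F,M)=0$ for all $M\in\mathcal M$.*

If $\mathcal M$ contains all simple modules, then $H$ is the $p$-class field tower of $KF$. For smaller $\mathcal M$, the tower of $K$ is not required to be finite.

Our motivation is a question from [Io]. Let $\bar\rho:G_F\to\mathrm{GL}_2(\mathbb F_p)$ be absolutely irreducible. We call $\bar\rho$ *primitive* if its projective image is not dihedral, counting the four-group as dihedral.

**Definition.** A deformation $\rho$ of $\bar\rho$ to an Artinian ring is *unramified* if no place ramifies in $F(\rho)/F(\bar\rho)$, the extension of the fields that they cut out. We write $R^{\rm ur}(\bar\rho)$ for the universal ring of such deformations.

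**Question** ([Io]). Which rings are of the form $R^{\rm ur}(\bar\rho)$?

Iorga observes that the analogue of Vakil's Murphy's Law [Va] would be that all finite local rings occur. Her theorem concerns rings that map onto $\mathbb Z_5$ or $\mathbb Z_7$ with finite kernel. Representations whose image has order prime to $p$ cannot give a finite ring, since they have unramified lifts to $\mathbb Z_p$. Theorem 1 lets us use the projective image $\mathrm{PGL}_2(\mathbb F_p)$ instead.

Let $\mathcal E$ be the elliptic curve $X_0(\ell)$, where $\ell=17$ if $p\ne17$ and $\ell=11$ if $p=17$.

**Theorem 2.** *Let $p\ge5$.*

1. *For every finite local ring $R$ with residue field $\mathbb F_p$, there is a totally real field $F$ such that $\bar\rho=\mathcal E[p]|_{G_F}$ has image containing $\mathrm{SL}_2(\mathbb F_p)$ and $R^{\rm ur}(\bar\rho)\cong R$.*
2. *Let $R$ be a local ring that maps onto $\mathbb Z_p$ with finite kernel, and let $A$ be a finite abelian $p$-group, possibly trivial. There is a $\bar\rho$ with projective image $A_4$ such that $R^{\rm ur}(\bar\rho)\cong R[A]$.*

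Boston's strengthening of the unramified Fontaine–Mazur conjecture [Bo] predicts that universal unramified deformations have finite image. Under this condition the list in Theorem 2 is complete.

**Theorem 3.** *Let $p\ge7$. The rings $R^{\rm ur}(\bar\rho)$, for primitive $\bar\rho$ whose universal unramified deformation has finite image, are exactly the rings in Theorem 2.*

Allen and Calegari [AC, Corollary 3] proved that the image is finite for the representations in the next statement, which is therefore unconditional.

**Corollary.** *Let $p\ge7$. The rings $R^{\rm ur}(\bar\rho)$, for totally odd $\bar\rho$ over totally real fields with image containing $\mathrm{SL}_2(\mathbb F_p)$, are exactly the finite local rings with residue field $\mathbb F_p$.*

We do not prove Boston's conjecture; see [Lu] for recent progress. Dihedral representations, larger residue fields and the primes $2$ and $3$ are not treated.

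We now describe the proofs and their sources. As in [Oz] and [HMR], we solve embedding problems and absorb the resulting ramification by cyclic base change, using a large supply of units. We measure this supply one module at a time with dual Selmer groups, and choose primes in the manner of Wiles [Wi] and Ramakrishna [Ra]. Adjusting local behavior by an extra split prime goes back to Neukirch [Ne]. Killing commutators with decomposition groups is taken from [Oz] and [Io]. The additional ingredient in Theorem 1 is a counting argument that excludes non-split modules of length two.

Theorem 2 also needs a starting field for every $p$. The theorem of Wiles and Taylor–Wiles gives the vanishing of $h$ over $\mathbb Q$, but inertia of order $p$ has to be removed, including at $p$ itself. We do this by a non-Galois extension of degree $p$. It brings in twisted modules for which $h$ need not vanish, and we show how to prevent them from contributing.

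## 2. Strategy for proving Theorems 1 and 2

A *prime* is a finite place. We write $I_v\subset G_v\subset G_F$ for inertia and decomposition groups. A prime of $F$ is *bad* for a Galois extension $L/F$ if $p$ divides its ramification index. Let $\mathfrak g=\mathfrak{sl}_2(\mathbb F_p)$, with the adjoint action of $\mathrm{PGL}_2(\mathbb F_p)$.

The next two propositions are proved in Sections 4 and 5.

**Proposition 2.1.** *Let $1\to V\to\Gamma'\to\Gamma\to1$ be an extension of finite groups, with $V$ a simple $\Gamma$-module, and let $b\ge0$. There is a constant $C=C(\Gamma',b)$ with the following property. Let $L/F$ have group $\Gamma$, and let $\mathcal M$ be a set of simple modules containing $V$. Assume that*

- *$\zeta_p\notin L$, and the set $B_0$ of bad primes has at most $b$ elements,*
- *$h(L/F,M)=0$ and $a(L/F,M)\ge C$ for $M\in\mathcal M$,*
- *for each $v\in B_0$ we are given a lift $\pi_v:G_v\to\Gamma'$ of $G_v\to\Gamma$ that is trivial on $I_v\cap G_L$.*

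*Then $G_F\to\Gamma$ has a surjective lift $\pi:G_F\to\Gamma'$, cutting out a field $L'$, such that*

1. *$\pi|_{G_v}$ is conjugate to $\pi_v$ under $V$ for $v\in B_0$,*
2. *$L'/L$ is ramified above at most $|V|$ primes of $F$, all prime to $p$ and split completely in $L(\mu_p)$,*
3. *$h(L'/F,M)=0$ for $M\in\mathcal M$.*

**Proposition 2.2.** *Let $p\ge5$ and $C>0$, and let $\Delta$ be $A_4$ or $\mathrm{PGL}_2(\mathbb F_p)$. There is a representation $\bar\rho:G_E\to\mathrm{GL}_2(\mathbb F_p)$ with projective image $\Delta$ whose projective splitting field $K/E$ satisfies the two conditions of Theorem 1 for $\mathcal M=\{\mathbb F_p,\mathfrak g\}$. In the second case, $E$ can be taken totally real, with $\bar\rho=\mathcal E[p]|_{G_E}$.*

*Proof of Theorem 1.* Choose normal subgroups $P=P_0\supset\dots\supset P_s=1$ of $\Gamma$ whose successive quotients are simple modules, and put $\Gamma_i=\Gamma/P_i$. Starting with $K/E$, we construct extensions $L_i/F_i$ with group $\Gamma_i$, with no bad primes, and with $h(L_i/F_i,M)=0$ for $M\in\mathcal M$.

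The degree $[L_i:K]$ will be a power of $p$, so $\zeta_p\notin L_i$. Each $F_{i+1}/F_i$ will be cyclic of degree $p$, which multiplies $a$ by $p$. Thus one constant $C$ suffices for all steps.

Apply Proposition 2.1 to $\Gamma_{i+1}\to\Gamma_i$ to get $L'/F_i$. It has at most $|\Gamma|$ bad primes $v$. Each has norm $1$ modulo $p$ and inertia of order $p$. Choose a ramified character $\chi_v:G_v\to\mathbb Z/p$ at each of them. Since $I_v$ has only one quotient of order $p$, the character $\chi_v$ is trivial on $I_v\cap G_{L'}$.

Apply the proposition again, to $\Gamma_{i+1}\times\mathbb Z/p\to\Gamma_{i+1}$, with the local lifts defined by the $\chi_v$. Call the resulting field $L_{i+1}$, and let $F_{i+1}$ be the fixed field of $\Gamma_{i+1}$. Every inertia group of $L_{i+1}/F_i$ either has order prime to $p$ or projects isomorphically onto $\mathbb Z/p$. Hence $L_{i+1}/F_{i+1}$ has no bad primes. The group $\mathbb Z/p$ acts on the $\mathbb F_p$-space $\mathrm{Hom}_{\Gamma_{i+1}}(\mathrm{Cl}_{L_{i+1}},M)$ without nonzero invariants, so this space is zero.

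Take $F=F_s$ and $H=L_s$. The $p$-extension $H/KF$ has no bad primes, so it is unramified. ∎

## 3. Tools for the proof

Fix $L/F$ with group $\Gamma$ and $\zeta_p\notin L$. Put $L_1=L(\mu_p)$ and $\Gamma_1=\mathrm{Gal}(L_1/F)$. For a $\Gamma$-module $N$, put $N^*=\mathrm{Hom}(N,\mu_p)$, and write $h(N)$ and $a(N)$ for the invariants of $L/F$. We identify $\mu_p$ with $\mathbb F_p$ as a group, and use $^\vee$ for the linear dual.

The normal subgroup $\mathrm{Gal}(L_1/L)$ has order prime to $p$ and acts on $N^*$ by a nontrivial character. So $H^i(\Gamma_1,N^*)=0$ for all $i$, and
$$H^1(F,N^*)\longrightarrow\mathrm{Hom}_{\Gamma_1}(G_{L_1},N^*)\quad\text{is injective.}\tag{3.1}$$
By Chebotarev's theorem, an everywhere locally trivial class in $H^1(F,N^*)$ is therefore zero. By Poitou–Tate duality [NSW, Chapter VIII], the same holds in $H^2(F,N)$.

For a finite set $Q$ of primes of $F$, let $\mathcal H_Q(N)$ be the space of equivariant homomorphisms $G_L\to N$ unramified outside the primes above $Q$. Class field theory gives $h(N)=\dim\mathcal H_\emptyset(N)$.

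For each prime $v$, let
$$\mathcal L_v(N)=\ker\big(H^1(G_v,N)\to H^1(I_v\cap G_L,N)\big).$$
This contains the unramified classes with codimension $\delta_v(N)=\dim H^1(\bar I_v,N)^{G_v}$, where $\bar I_v$ is the image of $I_v$ in $\Gamma$. If $v$ is not bad, then $\delta_v(N)=0$, and $G_v/(I_v\cap G_L)$ has $p$-cohomological dimension one.

For a finite set $B$ of primes, let $S_B(N)\subset H^1(F,N)$ consist of the classes that vanish at $B$ and lie in $\mathcal L_v(N)$ elsewhere. Its dual Selmer group is the finite group
$$D_B(N)=\{\phi\in H^1(F,N^*):\phi_v\in\mathcal L_v(N)^\perp\text{ for all }v\notin B\}.$$
Put $D(N)=D_\emptyset(N)$. The Greenberg–Wiles formula [DDT, Theorem 2.19] reads
$$\dim D_B(N)=\dim S_B(N)-\dim N^\Gamma+a(N)+\sum_{v\in B}\dim N^{G_v}-\sum_{v\notin B}\delta_v(N).\tag{3.2}$$

Fix $g\in\Gamma_1$ with $g^2=1$, acting trivially on $\mu_p$. A prime $q\nmid p$ is *auxiliary* if it is unramified in $L_1$ and has a Frobenius element $\sigma_q\in G_q$ mapping to $g$. Evaluation at a generator $\tau_q$ of tame inertia identifies $H^1(G_q,N)/H^1_{\rm ur}(G_q,N)$ with $N^g$. We normalize $\tau_q$ so that the local Tate pairing of a class $c$ with an unramified class $\phi$ is
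$$\langle c,\phi\rangle_q=\langle\phi(\sigma_q),c(\tau_q)\rangle.$$
For $m\in N^g$, let $e_q(m)$ be the functional $\phi\mapsto\langle\phi(\sigma_q),m\rangle$.

**Lemma 3.1.** *Take finitely many classes $\phi\in H^1(F,N^*)$ and $f\in\mathcal H_\emptyset(N)$, for various $N$. Let $\Omega/L_1$ be the extension they cut out, and put $X=\mathrm{Gal}(\Omega/L_1)$. For each $x\in X$ there are infinitely many auxiliary $q$ such that, for a suitable choice of $G_q$ and $\sigma_q$,*
$$e_q(m)(\phi)=\langle\phi(x),m\rangle\quad(m\in N^g),\qquad f(\sigma_q^2)=(1+g)f(x).$$

*Proof.* Since $|X|$ is odd, $g$ has a lift $\tilde g\in\mathrm{Gal}(\Omega/F)$ with $\tilde g^2=1$. Choose $\sigma_q$ mapping to $x\tilde g$. The cocycle relation gives $(1+g)\phi(\tilde g)=0$, so $\phi(\tilde g)$ is orthogonal to $N^g$. Both formulas follow. ∎

**Lemma 3.2.** *Let $c_v\in H^1(G_v,N)$ be given for $v\in B$. Let $q\notin B$ be auxiliary and $m\in N^g$. Suppose that*
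$$e_q(m)(\phi)=-\sum_{v\in B}\langle c_v,\phi\rangle_v\quad\text{for all }\phi\in D_B(N).$$
*Then some $c\in H^1(F,N)$ restricts to $c_v$ for $v\in B$, has $c(\tau_q)=m$, and lies in $\mathcal L_v(N)$ at all other primes.*

*Proof.* By Poitou–Tate duality [MR, Theorem 2.3.4], the classes lying in $\mathcal L_v(N)$ outside $B\cup\{q\}$ map onto the annihilator of $D_B(N)$ in $\bigoplus_{v\in B}H^1(G_v,N)\oplus N^g$. ∎

**Lemma 3.3.** *There is a subspace $W(N)\subset D(N)^\vee$, of dimension at most $\dim H^2(\Gamma,N)$, such that*
$$\lambda_f:=\sum_{q\in Q}e_q(f(\tau_q))\in W(N)$$
*for every finite set $Q$ of auxiliary primes and every $f\in\mathcal H_Q(N)$. If some inertia group has index prime to $p$ in $\Gamma$, we can take $W(N)=0$.*

*Proof.* The subgroup $G_q\cap G_L$ has index at most $2$ in $G_q$, so the restriction of $f$ to it extends uniquely to a class $f_q\in H^1(G_q,N)$. We have $\lambda_f(\phi)=\sum_q\langle f_q,\phi\rangle_q$. Thus $\lambda_f$ is independent of choices, and is linear in $f\in\bigcup_Q\mathcal H_Q(N)$. Let $W(N)$ be the image of $f\mapsto\lambda_f$.

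Suppose that the transgression of $f$ in $H^2(\Gamma,N)$ vanishes. Then $f$ extends to a class in $H^1(F,N)$, which lies in $\mathcal L_v(N)$ for $v\notin Q$. Global reciprocity gives $\lambda_f=0$. So $f\mapsto\lambda_f$ factors through the transgression, which proves the bound.

For the last claim we may assume that $p$ divides $|\Gamma|$. If $\bar I_v$ has index prime to $p$, then $v$ is not auxiliary, so $f$ vanishes on $I_v\cap G_L$. Its transgression therefore restricts to zero in $H^2(\bar I_v,N)$, and this restriction map is injective. ∎

## 4. Proof of Proposition 2.1

We take $g=1$. Implied constants depend only on $\Gamma'$ and $b$.

We will use the following observation several times. *If $y$ generates the module $N$, and $\phi\in H^1(F,N^*)$ satisfies $\langle\phi(x),y\rangle=0$ for all $x\in G_{L_1}$, then $\phi=0$.* Indeed, $\phi(G_{L_1})$ is a submodule orthogonal to $y$, hence to $N$, and (3.1) applies. Consequently, the homomorphism
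$$G_{L_1}\to D_B(N)^\vee,\qquad x\mapsto\big(\phi\mapsto\langle\phi(x),y\rangle\big)\tag{4.1}$$
is surjective for every $B$.

**Step 1: primes that will kill commutators.** Choose a basis $v_1,\dots,v_n$ of $V$. We choose a set $B_1$ of auxiliary primes $q_{ij}$, for $i<j$, one at a time. At each new prime $q$ we require
$$e_q(m)\notin W(M)+\sum_{q'\text{ earlier}}e_{q'}(M)\qquad\text{for all }M\in\mathcal M,\ 0\ne m\in M.$$
The subspace on the right has dimension $O(1)$, while $\dim D(M)\ge C-O(1)$ by (3.2). By the surjectivity of (4.1), each of the $O(1)$ pairs $(M,m)$ excludes a proportion $O(p^{-C})$ of the elements $x$ in Lemma 3.1. So the choice is possible when $C$ is large.

Lemma 3.3 now shows that an element of $\mathcal H_{B_1}(M)$ cannot ramify. Since $h(M)=0$, we get
$$\mathcal H_{B_1}(M)=0\qquad(M\in\mathcal M).\tag{4.2}$$
At $q_{ij}$, prescribe the local lift $\pi_{q_{ij}}:G_{q_{ij}}\to V$ that sends $\tau_{q_{ij}}$ to $v_i$ and $\sigma_{q_{ij}}$ to $v_j$.

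**Step 2: the embedding problem.** At each $v\notin B_0\cup B_1$ there is a local lift $\pi_v$ trivial on $I_v\cap G_L$, by cohomological dimension. The obstruction in $H^2(F,V)$ is thus locally trivial, and hence zero. Let $\pi_0:G_F\to\Gamma'$ be a lift.

Let $B\supset B_0\cup B_1$ be a finite set outside which $\pi_0$ is trivial on $I_v\cap G_L$. For $v\in B$, write $\pi_v=c_v\pi_0|_{G_v}$, with $c_v$ a cocycle in $V$. Fix $0\ne m\in V$.

Let $Y$ run over the $O(1)$ equivalence classes of module extensions
$$0\to M\to Y\to V\to0,\qquad M\in\mathcal M.$$
Form the group $X$ of Lemma 3.1 for $D_B(V)$ and all the $D(Y)$. By the surjectivity of (4.1), the set
$$X_0=\Big\{x\in X:\langle\phi(x),m\rangle=-\sum_{v\in B}\langle c_v,\phi\rangle_v\text{ for all }\phi\in D_B(V)\Big\}$$
is a coset of $X_1=\ker(X\to D_B(V)^\vee)$.

Take $x\in X_0$ and a corresponding auxiliary prime $q\notin B$. Lemma 3.2 gives a cocycle $c$, and we put $\pi=c\pi_0$. This lift is conjugate under $V$ to $\pi_v$ at each $v\in B$. It is surjective, because $\pi(\tau_q)=m$ and $V$ is simple. The extension $L'/L$ is ramified exactly above $B_1\cup\{q\}$. This proves (1) and (2) for every choice of $x$.

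**Step 3: the choice of $x$.** Put $U(Y)=W(Y)+\sum_{q'\in B_1}e_{q'}(Y)$. This subspace of $D(Y)^\vee$ has dimension $O(1)$ and does not depend on $x$. We claim that $x$ can be chosen so that
$$e_q(y)\notin U(Y)\quad\text{whenever $y$ generates $Y$ and maps to $m$.}\tag{4.3}$$

Fix such a pair $(Y,y)$, and consider the image of $X_1$ in $D(Y)^\vee$ under (4.1). Suppose that $\phi\in D(Y)$ annihilates it. By the definition of $X_1$, there is $\phi'\in D_B(V)$ with $\langle\phi(\cdot),y\rangle=\langle\phi'(\cdot),m\rangle$ on $X$. The observation above gives $\phi=\iota\phi'$, where $\iota:V^*\to Y^*$ is the inclusion. For $v\notin B_0$, the map $\mathcal L_v(Y)\to\mathcal L_v(V)$ is surjective, again by cohomological dimension. It follows that $\phi'\in D_{B_0}(V)$.

The image of $X_1$ therefore has dimension at least $\dim D(Y)-\dim D_{B_0}(V)$. Since $h(V)=0$, we have $S_{B_0}(V)\subset H^1(\Gamma,V)$. Formula (3.2) gives
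$$\dim D(Y)\ge a(M)+a(V)-O(1),\qquad\dim D_{B_0}(V)\le a(V)+O(1).$$
So the image has dimension at least $C-O(1)$, and the pair $(Y,y)$ excludes a proportion $O(p^{-C})$ of $X_0$. There are $O(1)$ pairs, and the claim follows.

**Step 4: the class group of $L'$.** Suppose that $h(L'/F,M)\ne0$ for some $M\in\mathcal M$. Then there is an unramified extension $L''/L'$, Galois over $F$, whose Galois group is the module $M$. The group $Y=\mathrm{Gal}(L''/L)$ is a central extension of $V$ by $M$.

The image of $\tau_{q_{ij}}$ in $Y$ has order $p$, because $L''/L'$ is unramified. As $q_{ij}$ has norm $1$ modulo $p$, this image commutes with that of $\sigma_{q_{ij}}$. Thus lifts of $v_i$ and $v_j$ commute, and $Y$ is abelian. It is generated by $M$ and inertia groups of order $p$, so it has exponent $p$. Hence $Y$ is one of the modules of Step 2.

The surjection $f:G_L\to Y$ lies in $\mathcal H_{B_1\cup\{q\}}(Y)$, and $y=f(\tau_q)$ maps to $m$. Lemma 3.3 gives $e_q(y)\in U(Y)$, so $y$ does not generate $Y$, by (4.3). The quotient of $Y$ by the submodule generated by $y$ is then $M$. So $f$ induces a nonzero element of $\mathcal H_{B_1}(M)$, contradicting (4.2). ∎

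## 5. Proof of Proposition 2.2

In this section $g$ has order $2$. We first bound the effect on $h$ of a base change of degree $p$, which need not be Galois.

**Lemma 5.1.** *Assume that some inertia group of $L/F$ has index prime to $p$ in $\Gamma$. Let $\mathcal N$ be a set of pairwise non-isomorphic simple modules $N$ with $\dim N^g=1$ and $H^1(\Gamma,N)=0$. Let $\chi\in\mathcal N$ be one-dimensional, with $\mathcal N\otimes\chi=\mathcal N$. Let $t\ge1$ satisfy*
$$\dim D(\chi)\ge t-1,\qquad\dim D(N)\ge t\quad(\chi\ne N\in\mathcal N).$$
*Let classes $\xi_v\in\mathcal L_v(\chi)$ be given on a finite set $B$ of primes.*

*Then there is $\xi\in H^1(F,\chi)$ with these localizations that defines a surjection $G_F\to\chi\rtimes\Gamma$. If $L'$ is the field cut out and $F'$ is the fixed field of $\Gamma$, we can arrange that*

1. *$L'/L$ is ramified above exactly $t$ primes of $F$, all auxiliary, and $L'/F'$ is unramified above them,*
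2. *for every $N\in\mathcal N$,*
$$h(L'/F',N)\le h(N)+\sum_{j=1}^{p-1}\max\big(h(N\otimes\chi^{-j})-t,\,0\big).$$

Here $L'=LF'$, and $L'(\mu_p)/F'$ again has group $\Gamma_1$. So we may use the same $g$ when applying the lemma repeatedly.

*Proof.* We choose distinct auxiliary primes $q_1,\dots,q_t\notin B$ in turn. At step $i$ we impose the following conditions.

(a) For each $N\in\mathcal N$, except $N=\chi$ when $i=t$, choose a nonzero $\phi_{N,i}\in D(N)$ annihilated by $e_{q_k}(N^g)$ for all $k<i$. It exists by the assumption on dimensions. We require that $e_{q_i}(N^g)$ does not annihilate it.

(b) For each $N$, choose if possible a nonzero $f\in\mathcal H_\emptyset(N)$ that vanishes on the classes of all primes of $L$ above $q_1,\dots,q_{i-1}$. We require $f(\sigma_{q_i}^2)\ne0$. Note that $\sigma_{q_i}^2$ is a Frobenius element at a prime of $L$ above $q_i$.

(c) If $i=t$, choose ramified local classes at $q_1,\dots,q_{t-1}$. We require the hypothesis of Lemma 3.2 for these classes and the $\xi_v$, with $q=q_t$ and a nonzero $m\in\chi$.

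By Lemma 3.1 and (3.1), it suffices to prescribe the values of finitely many equivariant homomorphisms from $G_{L_1}$ to the simple $\Gamma_1$-modules $N$ and $N^*$. These modules are pairwise non-isomorphic, because $\zeta_p\notin L$. Each receives at most one homomorphism, which is nonzero, except that in (c) the one-dimensional module $\chi^*$ receives a linearly independent family. The product of all these homomorphisms is therefore surjective, and $q_i$ exists.

Lemma 3.2 now gives $\xi$. Put $Q=\{q_1,\dots,q_t\}$. The inertia group at each prime of $Q$ is $T=\mathrm{Gal}(L'/L)$, which proves (1).

Let $\mathcal H^0(N)\subset\mathcal H_\emptyset(N)$ consist of the homomorphisms that vanish on all primes above $Q$. By (b),
$$\dim\mathcal H^0(N)\le\max(h(N)-t,0).\tag{5.1}$$

*Claim. For $N\in\mathcal N$, every $z\in\mathrm{Hom}_{\chi\rtimes\Gamma}(\mathrm{Cl}_{L'},N)$ is the restriction to $G_{L'}$ of an element of $\mathcal H_\emptyset(N)$.*

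Suppose that $z\ne0$, and let $L''/L'$ be the unramified extension it cuts out. The group $\mathrm{Gal}(L''/L)$ is a central extension of the cyclic group $T$, so it is abelian. It is generated by $N$ and an inertia group of order $p$, so it is a module extension of $\chi$ by $N$. This extension splits, since $H^1(\Gamma,N\otimes\chi^{-1})=0$. Thus $z$ extends to some $f\in\mathcal H_Q(N)$.

If $N=\chi$, subtract a multiple of $\xi|_{G_L}$ to make $f$ unramified above $q_t$. This does not change $z$. If $f$ is still ramified, take the largest $i$ with $f(\tau_{q_i})\ne0$. Then $\lambda_f(\phi_{N,i})\ne0$ by (a), whereas $W(N)=0$ by Lemma 3.3. This contradiction proves the claim.

Let $s$ generate $T$, and put $Z=\mathrm{Hom}_\Gamma(\mathrm{Cl}_{L'},N)$. Let $Z_j$ be the subspace that vanishes on $(s-1)^j\mathrm{Cl}_{L'}$, so that $Z_0=0$ and $Z_p=Z$. For $z\in Z_{j+1}$, put $z_j=z\circ(s-1)^j$. In $\mathbb F_p[T]$ we have
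$$(\gamma^{-1}s\gamma-1)^j\equiv\chi(\gamma)^{-j}(s-1)^j\pmod{(s-1)^{j+1}}\qquad(\gamma\in\Gamma).$$
Hence $z\mapsto z_j$ embeds $Z_{j+1}/Z_j$ in $\mathrm{Hom}_{\chi\rtimes\Gamma}(\mathrm{Cl}_{L'},N\otimes\chi^{-j})$.

By the claim, $z_j=f\circ\mathrm{Norm}_{L'/L}$ for some $f\in\mathcal H_\emptyset(N\otimes\chi^{-j})$. The primes of $L'$ above $Q$ are fixed by $s$, and their norms are the primes of $L$ above $Q$. For $j\ge1$ they are killed by $z_j$, so $f\in\mathcal H^0(N\otimes\chi^{-j})$. Summing over $j$ and using (5.1) proves (2). ∎

In both cases below, $g$ is an involution in the commutator subgroup of $\Gamma_1$. It acts trivially on every character, and acts on $\mathfrak g$ with eigenvalues $1,-1,-1$.

### The case $\Delta=A_4$

Let $L$ be the splitting field of $x^4-x-1$, a polynomial with Galois group $S_4$ and discriminant $-283$. It is an unramified $A_4$-extension of $F=\mathbb Q(\sqrt{-283})$. Its largest abelian subfield is $F$, so $\zeta_p\notin L$.

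The obstruction to lifting $G_F\to A_4$ to $\mathrm{SL}_2(\mathbb F_3)$ is a locally trivial Brauer class, so it vanishes. The group $\mathrm{SL}_2(\mathbb F_3)$ is the unit group of the Hurwitz quaternions, and therefore embeds in $\mathrm{SL}_2(\mathbb Z_p)$. Reduction modulo $p$ gives $\bar\rho$.

The class number of $F$ is $3$, so $h(\mathbb F_p)=0$. If $h(\mathfrak g)\ne0$, there would be a field of degree $24p^3\ge3000$ with root discriminant $\sqrt{283}<17$. But all fields of such degree have root discriminant greater than $20$, by the unconditional Odlyzko bounds [Od]. So $h(\mathfrak g)=0$.

Apply Lemma 5.1 repeatedly, with $\mathcal N=\{\mathbb F_p,\mathfrak g\}$, $\chi$ trivial, $t=1$ and $B=\emptyset$. Its hypotheses hold because $p\nmid|A_4|$, and because (3.2) gives $\dim D(\mathfrak g)\ge3$. Each step preserves $h=0$ and multiplies $a$ by $p$. This proves the first case.

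### The case $\Delta=\mathrm{PGL}_2(\mathbb F_p)$

The curves $X_0(17)$ and $X_0(11)$ are semistable, have discriminants $-17^4$ and $-11^5$, and have $4$ and $5$ points over $\mathbb F_2$. So inertia at $\ell$ acts on $\bar\rho=\mathcal E[p]$ through a group of order $p$, and $p\nmid\#\mathcal E(\mathbb F_2)$. By [Se, §5.4], $\bar\rho$ is surjective. Let $K_0/\mathbb Q$ be its projective splitting field.

The set $B$ of bad primes consists of $\ell$ and possibly $p$. If $p\in B$, then $\mathcal E$ is ordinary at $p$. For $v\in B$, the projective representation of $G_v$ is conjugate to
$$\begin{pmatrix}\alpha_v&\beta_v\\0&1\end{pmatrix}.$$
Here $\alpha_\ell$ is the mod $p$ cyclotomic character, and $\alpha_p$ agrees with that character on inertia. Since $p\ge5$ and $\ell^2\not\equiv1\pmod p$, we have $\alpha_v^2\ne1$.

Choose a prime $r\equiv1\pmod{p-1}$ other than $p$ and $\ell$. By the Grunwald–Wang theorem, there is an even character $\psi:G_{\mathbb Q}\to\mathbb F_p^\times$ with $\psi|_{G_v}=\alpha_v$ for $v\in B$ and $\psi(I_r)=\mathbb F_p^\times$. The special case of that theorem does not arise, since nothing is prescribed at $2$.

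Put $L=K_0\,\mathbb Q(\psi)$, which has group $\Gamma=\Delta\times\mathbb F_p^\times$. Every subfield of $L$ unramified at $r$ lies in $K_0$, and $\Delta^{\rm ab}$ has order $2$. So $\zeta_p\notin L$. Let
$$\mathcal N=\{\psi^j,\ \mathfrak g\otimes\psi^j:0\le j\le p-2\}.$$

Let $U\subset\Delta$ be the upper unipotent group, a Sylow $p$-subgroup. It acts on $\mathfrak g$ by one Jordan block of size $3<p$. Thus $H^1(U,\mathbb F_p)$ and $H^1(U,\mathfrak g)=\mathrm{Hom}(U,\mathfrak g_U)$ are one-dimensional, and $\mathrm{diag}(\alpha,1)$ acts on them by $\alpha^{-1}$ and $\alpha^{-2}$. It follows that
$$H^1(\Gamma,N)=0,\quad\delta_v(N)\le1\quad(N\in\mathcal N),\qquad\delta_v(\mathbb F_p)=\delta_v(\mathfrak g)=0.\tag{5.2}$$
Inertia at $\ell$ has index prime to $p$ in $\Gamma$, as Lemma 5.1 requires.

**Step 1: $h(\mathbb F_p)=h(\mathfrak g)=0$ over $\mathbb Q$.** Let $N$ be one of these two modules. By the proof of Lemma 3.3, each element of $\mathcal H_\emptyset(N)$ extends to a class in $S_\emptyset(N)$. By (5.2), this class is unramified everywhere. For $N=\mathbb F_p$ it is therefore zero.

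For $N=\mathfrak g$, the class defines a deformation of $\bar\rho$ to $\mathbb F_p[\varepsilon]$ with cyclotomic determinant that is constant on every inertia group. Such a deformation is minimally ramified and is finite flat at $p$. By the theorem of Wiles and Taylor–Wiles [DDT, Theorem 3.42], the minimal deformation ring is the Hecke algebra of the weight two newforms of level $\Gamma_0(\ell)$ that lift $\bar\rho$. This algebra is $\mathbb Z_p$, since $X_0(\ell)$ has genus one. So the class is zero.

**Step 2: raising the degree.** We apply Lemma 5.1 repeatedly with $\chi$ trivial, taking $\xi_v$ nonzero and unramified at the bad primes. These primes are then inert, so there are always at most two of them, with unchanged inertia groups. The base field $F$ stays totally real. Since $\bar\rho$ is odd and $\psi$ is even, $a(N)=n:=[F:\mathbb Q]$ for all $N\in\mathcal N$. Inequality (2) preserves the vanishing of $h(\mathbb F_p)$ and $h(\mathfrak g)$.

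The first time, use only the modules $\mathbb F_p$ and $\mathfrak g$, with $t=1$. This is allowed, because (3.2) and (5.2) give $\dim D(\mathfrak g)\ge1$. From then on $n\ge5$, and (3.2) gives $\dim D(N)\ge n-3$ for all $N\in\mathcal N$. So we can use all of $\mathcal N$, with $t=n-3\ge2n/5$.

Let $\eta$ and $\eta'$ be the maximum of $h$ on $\mathcal N$ before and after one step. If $\eta\le t$, then $\eta'\le\eta$. If $\eta>t$, then
$$\frac{\eta'}{pn}\le\frac{p\eta-(p-1)t}{pn}\le\frac\eta n-\frac8{25}.$$
The second case cannot continue forever. We therefore reach a field $F$ with $n\ge\max(C,5)$ and $h(N)\le n-3$ for all $N\in\mathcal N$.

**Step 3: removing the bad primes.** Apply Lemma 5.1 once more, with $\chi=\psi$, $t=n-3$, and $\xi_v$ the restriction of the cocycle $\beta_v$ at each bad prime. This class lies in $\mathcal L_v(\psi)$, since it vanishes on $G_v\cap G_L$. The sum in (2) is zero, so $h(L'/F',\mathbb F_p)=h(L'/F',\mathfrak g)=0$.

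The group $G_F$ acts on the $p$ embeddings of $F'$ over $F$ by the affine maps $u\mapsto\psi(\sigma)u+\xi(\sigma)$ of $\mathbb F_p$. A complex conjugation acts by a translation of order at most $2$, hence trivially. So $F'$ is totally real.

At a bad prime $v$ of $L/F$, the extension $L'/L$ is unramified. An inertia element of order $p$ in $\mathrm{Gal}(L'/F)$ therefore has $\psi=1$ and $\xi=\beta_v\ne0$. It acts without fixed points, so it lies in no conjugate of $\Gamma$. Together with (1), this shows that $L'/F'$ has no bad primes.

Take $E=F'$ and $K=K_0E$. Since $[L':K]$ is prime to $p$, the vanishing of $h$ descends from $L'$ to $K$. Finally, $a(K/E,\mathbb F_p)=a(K/E,\mathfrak g)=[E:\mathbb Q]\ge C$. ∎

## 6. Proof of Theorem 2

Let $p\ge5$, and let $(R_0,\Delta)$ be either $(\mathbb F_p,\mathrm{PGL}_2(\mathbb F_p))$ or $(\mathbb Z_p,A_4)$, with $\Delta\subset\mathrm{PGL}_2(R_0)$ as above. In both cases $\mathfrak g$ is absolutely simple and $H^1(\Delta,\mathfrak g)=0$.

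Let $(R,\mathfrak m)$ be a local ring with a surjection to $R_0$ whose kernel $I$ is finite. Let $\Gamma_R$ be the preimage of $\Delta$ in $\mathrm{PGL}_2(R)$, and let $P_R$ be the kernel of $\Gamma_R\to\Delta$.

The next two lemmas are projective variants of results of Dorobisz [Do] and Eardley–Manoharmayum [EM], who realized complete noetherian local rings as deformation rings of abstract profinite groups. The use of the Frattini subgroup follows [Io]. We work in $\mathrm{PGL}_2$ because the determinant on $1+M_2(I)$ would give additional deformations.

**Lemma 6.1.** *Every chief factor of $\Gamma_R$ in $P_R$ is $\mathfrak g$, and the Frattini quotient of $P_R$ is $\mathfrak g\otimes I/\mathfrak mI$.*

*Proof.* Let $P_n$ be the congruence subgroup of level $I_n=\mathfrak m^nI$. Then $P_n/P_{n+1}\cong\mathfrak g\otimes I_n/I_{n+1}$, which gives the first claim. For $x\in I$, $y\in I_n$ and $X,Y\in\mathfrak{sl}_2(\mathbb Z)$, we have
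$$[1+xX,1+yY]\equiv1+xy[X,Y],\qquad(1+yY)^p\equiv1+pyY\pmod{I_{n+2}}.$$
Also $\mathfrak m=I+pR$ and $[\mathfrak g,\mathfrak g]=\mathfrak g$. So commutators and $p$-th powers generate $P_{n+1}$ modulo $P_{n+2}$ for every $n\ge0$. Hence the Frattini subgroup is $P_1$. ∎

**Lemma 6.2.** *The inclusion $\Gamma_R\subset\mathrm{PGL}_2(R)$ is the universal deformation of $\Gamma_R\to\mathrm{PGL}_2(\mathbb F_p)$.*

*Proof.* The deformation functor is pro-representable, since $\mathfrak g^\Delta=0$. By [Sc], it suffices to show that the natural map to it from $\mathrm{Hom}(R,-)$ is bijective on tangent spaces and smooth.

We first record a fact for the case $R_0=\mathbb F_p$.

$(*)$ *If $r:\Gamma_R\to\mathrm{PGL}_2(\mathbb Z/p^2)$ is a lift, then $r|_{P_R}\in\mathrm{Hom}(P_R,\mathfrak g)$ does not extend to a class in $H^1(\Gamma_R,\mathfrak g)$.*

Otherwise, twisting $r$ would split $\mathrm{PGL}_2(\mathbb Z/p^2)\to\mathrm{PGL}_2(\mathbb F_p)$. But for $p\ge5$, every lift of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has $p$-th power $\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$.

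*Tangent spaces.* By Lemma 6.1 and the vanishing of $H^1(\Delta,\mathfrak g)$, we have maps
$$\big(\mathfrak m/(\mathfrak m^2,p)\big)^\vee\to H^1(\Gamma_R,\mathfrak g)\hookrightarrow\mathrm{Hom}_{\Gamma_R}(P_R,\mathfrak g)=(I/\mathfrak mI)^\vee,$$
whose composite is the natural one. If $R_0=\mathbb Z_p$, then $R=\mathbb Z_p\oplus I$ and the composite is bijective. If $R_0=\mathbb F_p$, it is the inclusion of the functionals on $\mathfrak m/\mathfrak m^2$ that kill $p$. A functional taking $p$ to $1$ comes from a ring map $R\to\mathbb Z/p^2$, so by $(*)$ it is not in $H^1(\Gamma_R,\mathfrak g)$. The first map is therefore bijective in both cases.

*Smoothness.* Let $S$ be an Artinian local ring with residue field $\mathbb F_p$, and let $J\subset S$ be an ideal of order $p$. Let $r$ be a lift to $S$ whose reduction modulo $J$ is induced by a map $R\to S/J$. By the result on tangent spaces, it suffices to lift this map to $S$. Equivalently, we must find a ring section of $R'=R\times_{S/J}S\to R$.

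Let $\mathfrak m'$ be the maximal ideal of $R'$, and put $I'=\ker(R'\to R_0)$. The lift $r$ gives a section $r'$ of $\Gamma_{R'}\to\Gamma_R$. So the kernel of $P_{R'}\to P_R$ is not contained in the Frattini subgroup, and Lemma 6.1 gives $J\not\subset\mathfrak m'I'$.

We claim that $J\not\subset(\mathfrak m'^2,p)$. For $R_0=\mathbb Z_p$ this holds because $(\mathfrak m'^2,p)\cap I'=\mathfrak m'I'$. Suppose it fails for $R_0=\mathbb F_p$. Then $p$ and $J$ span the same line in $\mathfrak m'/\mathfrak m'^2$. Thus $R'$ maps onto $\mathbb Z/p^2$, and $r'$ gives a lift of $\Gamma_R$ to $\mathbb Z/p^2$. Also $p\in\mathfrak m^2$, so every equivariant map $P_R\to\mathfrak g$ extends to $H^1(\Gamma_R,\mathfrak g)$. This contradicts $(*)$.

By the claim, some map $R'\to\mathbb F_p[\varepsilon]$ is nonzero on $J$. Then $R'\cong R\times_{\mathbb F_p}\mathbb F_p[\varepsilon]$, and the section exists. ∎

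*Proof of Theorem 2.* Put $\Gamma=\Gamma_R\times A$ and $P=P_R\times A$, with $A=1$ in part (1). By Lemma 6.1 and Proposition 2.2, Theorem 1 applies with $\mathcal M=\{\mathbb F_p,\mathfrak g\}$. We obtain $H/KF/F$, and we restrict $\bar\rho$ to $G_F$. Its projective image is still $\Delta$. In part (1), the image therefore contains $\mathrm{SL}_2(\mathbb F_p)$. In that part $F$ is totally real, being a tower of cyclic extensions of odd degree over $E$.

As $p$ is odd, a lift $\rho$ of $\bar\rho$ to an Artinian ring $S$ is the same as a pair $(r,\theta)$. Here $r$ is a projective lift, and $\theta:G_F\to1+\mathfrak m_S$ is the quotient of $\det\rho$ by the Teichmüller lift of $\det\bar\rho$. Both $r$ and $\theta$ map $G_{KF}$ to $p$-groups, and $[F(\bar\rho):KF]$ is prime to $p$. So $\rho$ is unramified exactly when $r$ and $\theta$ are unramified over $KF$.

Every pair that factors through $\Gamma$ is unramified, because $H/KF$ is. Conversely, we show by induction on the length of $S$ that an unramified pair factors through $\Gamma$. If it does so modulo an ideal of order $p$, then $r|_{G_H}$ and $\theta|_{G_H}$ are unramified equivariant homomorphisms to $\mathfrak g$ and $\mathbb F_p$. They vanish by Theorem 1(3).

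The same induction shows that $r$ is trivial on $A$, since $\mathrm{Hom}_\Gamma(A,\mathfrak g)=0$. The character $\theta$ is trivial on $\Gamma_R$, which has no quotient of order $p$. By Lemma 6.2,
$$R^{\rm ur}(\bar\rho)\cong R\otimes_{\mathbb Z_p}\mathbb Z_p[A]=R[A].\qquad∎$$

## 7. Proof of Theorem 3

The representations constructed in Section 6 are primitive, and their universal unramified deformations have finite image. Conversely, let $\bar\rho$ have these two properties. Let $\Delta$ be its projective image and $K/F$ its projective splitting field.

The decomposition into pairs $(r,\theta)$ gives $R^{\rm ur}(\bar\rho)\cong R[A]$. Here $R$ classifies the unramified deformations with $\theta=1$. The group $A$ is the Galois group of the largest abelian $p$-extension of $F$ that becomes unramified over $K$, and it is finite by class field theory.

The ring $R$ is topologically generated over $\mathbb Z_p$ by traces [Ma]. There are finitely many of these, and they are integral over $\mathbb Z_p$, so $R$ is a finite $\mathbb Z_p$-module. Let $S$ be a local factor of the Artinian ring $R[1/p]$. A representation of a finite group over $S$ is conjugate to one over the coefficient field of $S$. As $S$ is generated by traces, it is a field.

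The projective image in $\mathrm{PGL}_2(S)$ is finite, and maps onto $\Delta$ with kernel a $p$-group. It is neither cyclic nor dihedral, so it is $A_4$, $S_4$ or $A_5$. Since $p\ge7$, its order is prime to $p$, and it is isomorphic to $\Delta$.

If $p$ divides $|\Delta|$, no such $S$ exists. Then $R[A]$ is a finite local ring.

Otherwise, the inclusion $\Delta\subset\mathrm{PGL}_2(\mathbb F_p)$ has universal deformation ring $\mathbb Z_p$, which gives a surjection $R\to\mathbb Z_p$. We have shown that the projective representation over $R/R_{\rm tors}\subset R[1/p]$ factors through $\Delta$. So $R\to R/R_{\rm tors}$ factors through this surjection. The kernel of $R\to\mathbb Z_p$ is therefore the finite ideal $R_{\rm tors}$. ∎

## References

[AC] P. Allen and F. Calegari, *Finiteness of unramified deformation rings*, Algebra Number Theory 8 (2014), 2263–2272.

[Bo] N. Boston, *Some cases of the Fontaine–Mazur conjecture, II*, J. Number Theory 75 (1999).

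[DDT] H. Darmon, F. Diamond and R. Taylor, *Fermat's Last Theorem*, Current Developments in Mathematics 1995, International Press.

[Do] K. Dorobisz, *The inverse problem for universal deformation rings and the special linear group*, arXiv:1308.1346.

[EM] T. Eardley and J. Manoharmayum, *The inverse deformation problem*, arXiv:1307.8356.

[HMR] F. Hajir, C. Maire and R. Ramakrishna, *On Ozaki's theorem realizing prescribed $p$-groups as $p$-class tower groups*, Algebra Number Theory 18 (2024), 771–786.

[Io] A. Iorga, *Murphy's Law for Galois Deformation Rings*, arXiv:2310.07105.

[Ki] K.-S. Kim, *Maximal unramified $p$-extensions with prescribed Galois groups: a quantitative refinement of Ozaki's theorem*, arXiv:2609.22766.

[Lu] Y. Luo, *On Boston's unramified conjecture for $\mathrm{GL}_2$ and McLeman's $(3,3)$-conjecture*, arXiv:2609.37252.

[Ma] B. Mazur, *Deforming Galois representations*, in Galois Groups over $\mathbb Q$, Springer, 1989.

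[MR] B. Mazur and K. Rubin, *Kolyvagin systems*, Mem. Amer. Math. Soc. 168 (2004).

[MS] C. Maire and K. Sankara, *On $S$-split $p$-Hilbert class field towers with prescribed Galois groups*, arXiv:2508.07946.

[Ne] J. Neukirch, *On solvable number fields*, Invent. Math. 53 (1979).

[NSW] J. Neukirch, A. Schmidt and K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[Od] A. Odlyzko, *Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results*, Sém. Théor. Nombres Bordeaux 2 (1990).

[Oz] M. Ozaki, *Construction of maximal unramified $p$-extensions with prescribed Galois groups*, Invent. Math. 183 (2011).

[Ra] R. Ramakrishna, *Lifting Galois representations*, Invent. Math. 138 (1999).

[Sc] M. Schlessinger, *Functors of Artin rings*, Trans. Amer. Math. Soc. 130 (1968).

[Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).

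[Va] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006).

[Wi] A. Wiles, *Modular elliptic curves and Fermat's Last Theorem*, Ann. of Math. 141 (1995).
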